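\documentclass[11pt]{amsart}

\title{Borel incomparable actions of non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1.4in]{geometry}
\usepackage{palatino, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]

\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ud}{\,\mathrm{d}}

\begin{document}

\begin{abstract}
We show that every countable non-amenable group has continuum many free,
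mixing, uniquely ergodic Borel actions whose orbit equivalence relations are
pairwise incomparable under Borel reducibility. In fact, none of these
relations has a countable-to-one Borel homomorphism to another. The actions
are obtained by Epstein's co-induction from affine actions of a free group on
the torus. The main step is to remove a single null set after which every
ergodic measure singular to the invariant one is hyperfinite.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ and $F$ be countable Borel equivalence relations on standard Borel
spaces $X$ and $Y$. A Borel map $f \colon X \to Y$ is a {\it homomorphism} if
$x E x'$ implies $f(x) F f(x')$, and a {\it reduction} if the converse holds
as well. We write $E \leq_B F$ when a reduction exists. Every reduction is
countable-to-one. A Borel action of a countable group $\Gamma$ has an orbit
equivalence relation $E_\Gamma$. We are concerned with how many relations, up
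to $\leq_B$, a single group can produce through free actions that preserve a
probability measure.

If $\Gamma$ is infinite and amenable, then by Dye \cite{Dye} and Ornstein and
Weiss \cite{OW} all its free, ergodic, measure preserving actions are orbit
equivalent. So there is only one such relation once null sets are discarded.
For orbit equivalence, the non-amenable case is also understood. Continuum
many inequivalent actions were found by Hjorth \cite{Hj05} for infinite groups
with property (T), by Gaboriau and Popa \cite{GP} for non-abelian free groups,
by Ioana \cite{Io11} for groups containing $\F_2$, and finally by Epstein
\cite{Ep} for all non-amenable groups. Her theorem has been strengthened to
non-classification results \cite{IKT, GaLu} and to stable orbit equivalence
\cite{BHI}.

For Borel reducibility less is known. Adams and Kechris \cite{AK} embedded the
Borel subsets of the reals, ordered by inclusion, into the countable Borel
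equivalence relations, ordered by $\leq_B$. They did so by varying the acting
group. Further incomparable families were obtained by Thomas \cite{Th} from
actions of $\SL_3(\Z)$, by Hjorth and Kechris \cite{HK} from actions of
product groups, and by Ioana \cite{Io16} from profinite actions with spectral
gap. Hjorth \cite{Hj12} found continuum many incomparable treeable relations,
and Conley and Miller \cite{CM1, CM2} found continuum many incomparable free
actions of each non-abelian free group. All these arguments use special
features of the groups involved. As far as we know, the analogue of Epstein's
theorem for $\leq_B$ has remained open, even for the class of groups
containing $\F_2$.

The difficulty is that a Borel reduction need not respect the measures. It may
send the whole source into a null set of the target. Making the target
uniquely ergodic does not prevent this, because the invariant measure carried
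by that null set can be infinite. Results about orbit equivalence, stable or
not, say nothing about such maps. We deal with them and prove the following.

\begin{theorem}\label{main}
Let $\Gamma$ be a countable non-amenable group and let $\Gamma \actson (X,\mu)$
be its Bernoulli shift with base $[0,1]$. Assume that some free, measure
preserving action of $\F_2$ on $(X,\mu)$ satisfies $E_{\F_2} \subseteq
E_\Gamma$ almost everywhere. Then there are a free Borel action of $\Gamma$ on
a standard Borel space $\Omega$ and an invariant Borel map from $\Omega$ onto
a Cantor set $C$ whose fibers $\Omega_t$ have these properties:
\begin{enumerate}
\item each $\Omega_t$ carries exactly one invariant probability measure
$m_t$, and $m_t$ is mixing;
\item if $s \neq t$ and $B \subseteq \Omega_s$ is Borel with $m_s(B) > 0$, then
there is no countable-to-one Borel homomorphism from $E_\Gamma|B$ to
$E_\Gamma|\Omega_t$.
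\end{enumerate}
\end{theorem}

By the theorem of Gaboriau and Lyons \cite{GL}, such an action of $\F_2$ exists
for every countable non-amenable $\Gamma$. This gives two corollaries.

\begin{cor}\label{cor:antichain}
Every countable non-amenable group has continuum many free Borel actions, each
with a mixing invariant probability measure, whose orbit equivalence relations
are pairwise incomparable under $\leq_B$. They remain incomparable when
restricted to arbitrary Borel sets of positive measure.
\end{cor}

Thus a countably infinite group is amenable exactly when all its free, ergodic,
measure preserving actions are Borel bireducible modulo null sets. The second
corollary says that the theorem of Adams and Kechris holds within the free
actions of any one non-amenable group.

\begin{cor}\label{cor:AK}
Let $\Gamma$ be a countable non-amenable group. To each Borel set $A \subseteq
2^{\N}$ one can assign a free Borel action of $\Gamma$, with orbit equivalence
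relation $E_A$, so that $E_A \leq_B E_{A'}$ if and only if $A \subseteq A'$.
\end{cor}

Our actions come from the construction introduced in \cite{Ep}, which
co-induces an action of $\Delta$ to an action of $\Gamma$ when only the orbits
of $\Delta$ sit inside those of $\Gamma$. In Section \ref{s:action} we apply it
to a family of affine actions of $\F_3$ on $\T^2$. In Section \ref{s:singular}
we remove a null set from the co-induced actions so that every remaining
ergodic singular measure is hyperfinite. This forces countable-to-one
homomorphisms between them to respect the measure classes. The proof uses a
separation theorem of Mokobodzki to approximate singular measures by absolutely
continuous ones. To the approximations we apply two arguments modeled on known
results about subrelations. One is Chifan and Ioana's theorem on Bernoulli
shifts \cite{CI}, which rests on Popa's spectral gap method \cite{Po}; see
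\cite{Fr} for a quantitative form over exact groups. The other is Ozawa's
theorem on $\SL_2(\Z) \actson \T^2$ \cite{Oz}. In Section \ref{s:proofthm} we
finish with relative property (T) and separability, following the method of
\cite{Hj05, GP, Io11}.

\section{The co-induced actions}\label{s:action}

In this section we construct the actions and record the structure needed later.

We fix some notation first. All spaces are standard Borel and all actions are
Borel. The space of probability measures on $Y$ is $P(Y)$. For measures,
$\|\cdot\|$ is the total variation norm, so that mutually singular probability
measures are at distance $2$. A countable group $\Gamma$ acts on $P(\Gamma)
\subseteq \ell^1(\Gamma)$ by left translation. Haar measure on $\T^2 =
\R^2/\Z^2$ is $h$, and $e_v(z) = \exp(2\pi i\, v \cdot z)$ for $v \in \Z^2$.
For $\delta \in \SL_2(\Z)$ we write $\delta^*$ for the inverse transpose, so
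that $e_v \circ \delta^{-1} = e_{\delta^* v}$.

\medskip

Let $\Gamma \actson (W,\mu_W)$ be measure preserving, let $(Z,\zeta)$ be a
probability space and let $I$ be a countable set. A {\it shift over $W$} is an
action of $\Gamma$ on $W \times Z^I$ of the form
\[ \gamma \cdot (x,z) = (\gamma x, z'), \qquad
   z'_{\alpha(\gamma,x)i} = T(\gamma,x,i)\, z_i . \]
Here $\alpha(\gamma,x)$ is a permutation of $I$ depending on $x$ in a Borel
way, and $T(\gamma,x,i)$ is an automorphism of $(Z,\zeta)$. A shift preserves
$\mu_W \times \zeta^I$. We call it {\it regular} if there are an orthonormal
basis $(e_v)_{v \in V}$ of the mean zero functions in $L^2(Z,\zeta)$ and a
Borel map $\chi \colon W \times I \times V \to \Gamma$ with the following
property. For all $\gamma, x, i, v$, the function $e_v \circ
T(\gamma,x,i)^{-1}$ is a scalar multiple of some $e_{v'}$, and
\begin{equation}\label{e:chi}
\chi(\gamma x, \alpha(\gamma,x)i, v') = \gamma\, \chi(x,i,v).
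\end{equation}
For example, the Bernoulli shift is a regular shift over a point, with $I =
\Gamma$, $\alpha(\gamma)i = \gamma i$, $T = \mathrm{id}$ and $\chi(i,v) = i$.

Regularity lets us turn vectors into probability measures on $\Gamma$. The
{\it monomials} $w(z) = \prod_{i \in F} e_{v_i}(z_i)$, with $F \subseteq I$
finite, form an orthonormal basis of $L^2(Z^I)$. If $F \neq \emptyset$, let
$\pi_x(w) \in P(\Gamma)$ be the average of the point masses at
$\chi(x,i,v_i)$, $i \in F$. Let $\pi_x(1)$ be the point mass at the identity.
For a unit vector $\xi \in L^2(Z^I)$ put
\[ Q_x(\xi) = \sum_w |\langle \xi, w \rangle|^2\, \pi_x(w) \in P(\Gamma). \]
Write $\gamma_x$ for the unitary of $L^2(Z^I)$ that transports functions from
the fiber over $x$ to the fiber over $\gamma x$.

\begin{lemma}\label{l:Q}
For a regular shift and unit vectors $\xi, \xi' \in L^2(Z^I)$,
\[ \| Q_{\gamma x}(\xi') - \gamma Q_x(\xi) \| \leq
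   2\|\xi' - \gamma_x \xi\| + 2|\langle \xi, 1 \rangle|^2 . \]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $\|Q_{\gamma x}(\xi') - Q_{\gamma
x}(\gamma_x\xi)\| \leq 2\|\xi' - \gamma_x\xi\|$. The unitary $\gamma_x$ fixes
$1$ and permutes the other monomials up to scalars. If it sends $w \neq 1$ to a
multiple of $w'$, then $\pi_{\gamma x}(w') = \gamma\pi_x(w)$ by \eqref{e:chi}.
So the sums defining $Q_{\gamma x}(\gamma_x\xi)$ and $\gamma Q_x(\xi)$ differ
only in the term $w = 1$.
\end{proof}

Now let $\Gamma$ and $(X,\mu)$ be as in Theorem \ref{main}, and let $\Delta =
\langle a,b,c \rangle \leq \F_2$ be free of rank three. Choose a
$\Gamma$-invariant conull Borel set $X_0 \subseteq X$ on which both groups act
freely and $E_\Delta \subseteq E_\Gamma$. By ergodicity of $\Gamma$, we may
also assume that all $\Gamma$-orbits in $X_0$ contain the same number of
$\Delta$-orbits. We regard $\Delta$ also as a subgroup of $\SL_2(\Z)$ in which
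every element other than the identity is hyperbolic. High powers of three
hyperbolic matrices without common eigenlines generate such a Schottky group.

For $s \in \T^2$, let $\Delta$ act on $(\T^2,h)$ by
\[ a \cdot_s z = az, \qquad b \cdot_s z = bz, \qquad c \cdot_s z = cz + s . \]
Then $\delta \cdot_s z = \delta z + \tau(\delta,s)$, where $\tau$ is continuous
in $s$. Epstein's co-induced space \cite[Section 2]{Ep} is the set of pairs
$(x,f)$ with $x \in X_0$ and
\[ f \colon \Gamma x \to \T^2, \qquad f(\delta x') = \delta \cdot_s f(x')
   \quad (\delta \in \Delta,\ x' \in \Gamma x). \]
Both groups act by moving the base point:
\[ \gamma \cdot_s (x,f) = (\gamma x, f), \qquad
   \delta \cdot_s (x,f) = (\delta x, f). \]
These actions are free and each $\Delta$-orbit lies in a $\Gamma$-orbit. The map
$p(x,f) = f(x)$ is $\Delta$-equivariant.

To put coordinates on this space, take Borel maps $g_i \colon X_0 \to X_0$,
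indexed by an initial segment $I$ of $\N$, such that $g_0(x) = x$ and
$(g_i(x))_{i \in I}$ lists exactly one point of each $\Delta$-orbit in $\Gamma
x$. They are obtained by enumerating $\Gamma$, starting with the identity, and
keeping the first point met in each $\Delta$-orbit. Setting $z_i = f(g_i(x))$
identifies the co-induced space, for every $s$, with
\[ (Y,m) = \big(X_0 \times (\T^2)^I,\ \mu \times h^I\big). \]
Define $\alpha(\gamma,x)i \in I$ and $d(\gamma,x,i) \in \Delta$ by
\begin{equation}\label{e:cocycle}
g_{\alpha(\gamma,x)i}(\gamma x) = d(\gamma,x,i)\, g_i(x).
\end{equation}
The action of $\Gamma$ becomes a shift over $X_0$, with $T(\gamma,x,i)z =
d(\gamma,x,i) \cdot_s z$, and $p$ becomes the coordinate $z_0$.

Let $E_s$ be the orbit equivalence relation of this action of $\Gamma$ on $Y$.
To treat all parameters at once, we let $\Gamma$ and $\Delta$ act on $(\T^2
\times Y, h \times m)$ by using $\cdot_s$ on $\{s\} \times Y$. We write $m_s$
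for the copy of $m$ on $\{s\} \times Y$.

\begin{lemma}\label{l:action}
These actions have the following properties.
\begin{enumerate}
\item\label{a:regular} The action $\Gamma \actson \T^2 \times Y$ is a regular
shift over $\T^2 \times X_0$.
\item\label{a:mixing} Each $m_s$ is mixing for $\Gamma$.
\item\label{a:skew} Write $\T^2 \times Y = W \times \T^2$, where the last factor
is the coordinate $z_0$ and $W = \T^2 \times X_0 \times (\T^2)^{I \setminus
\{0\}}$. Then $\Delta$ acts by
\[ \delta \cdot (w, z_0) = (\delta w,\ \delta z_0 + \tau(\delta,s)) \]
for a measure preserving action of $\Delta$ on $W$, where $s$ is the first
coordinate of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{a:regular} Use the characters $e_v$ with $v \in V = \Z^2 \setminus
\{0\}$. If $d = d(\gamma,x,i)$, then $e_v \circ T(\gamma,x,i)^{-1}$ is a
multiple of $e_{d^* v}$. A hyperbolic matrix does not have the eigenvalue $1$,
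so $\Delta$ acts freely on $V$. Hence there is a map $\kappa \colon V \to
\Delta$ with $\kappa(\delta^* v) = \delta\kappa(v)$. By \eqref{e:cocycle}, the
point
\[ x' = \kappa(v)^{-1} g_i(x) \in \Gamma x \]
does not change when $(x,i,v)$ is replaced by $(\gamma x, \alpha(\gamma,x)i,
d^*v)$. Let $\chi(x,i,v)$ be the element of $\Gamma$ that sends $x'$ to $x$. It
does not depend on $s$, and it satisfies \eqref{e:chi}.

\eqref{a:mixing} For finite $L \subseteq \Gamma$, let $\mcH_L$ consist of those
$\varphi \in L^2(Y)$ such that, for almost every $x$, the function
$\varphi(x,\cdot)$ lies in the closed span of the monomials $w \neq 1$ with
$\pi_x(w)$ supported in $L$. Then $\gamma \mcH_L = \mcH_{\gamma L}$, and
$\mcH_L \perp \mcH_{L'}$ when $L \cap L' = \emptyset$. The union of the spaces
$\mcH_L$ is dense in $L^2(Y) \ominus L^2(X_0)$, so the matrix coefficients of
this subspace vanish at infinity. Since the Bernoulli shift is mixing, so is
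$m_s$.

\eqref{a:skew} If $\delta x = \gamma x$, then $\alpha(\gamma,x)0 = 0$ and
$d(\gamma,x,0) = \delta$. This gives the formula. The action of $\Delta$
preserves the measure because it is given piecewise by elements of $\Gamma$.
\end{proof}

\section{The singular measures}\label{s:singular}

Here we study all the measures on the co-induced space, whether or not they
are invariant.

Let a countable group $G$ act on a space $Y$. We say that $\nu \in P(Y)$ is
{\it ergodic} if every invariant Borel set is null or conull. We say that $\nu$
is {\it hyperfinite} if $E_G$ is hyperfinite on some $\nu$-conull Borel set.
Our aim is the next theorem.

\begin{theorem}\label{t:singular}
There is a $\Gamma$-invariant Borel set $\Omega' \subseteq \T^2 \times Y$, conull
for $h \times m$, such that every ergodic $\nu \in P(\Omega')$ is either
hyperfinite or absolutely continuous with respect to some $m_s$.
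\end{theorem}

Until we come to its proof, $(Y,m)$ denotes a general probability space. We use
some standard facts about countable Borel equivalence relations; see
\cite{JKL, KM}. Hyperfiniteness passes from a complete section to the whole
space. It pulls back along countable-to-one homomorphisms and along equivariant
maps between free actions. For a quasi-invariant measure, a finite index
extension of an almost everywhere hyperfinite relation is almost everywhere
hyperfinite. An invariant probability measure for a free action of a
non-amenable group is never hyperfinite.

If $(\gamma_n)_{n \geq 1}$ enumerates $G$, then $\sum_n 2^{-n}(\gamma_n)_*\nu$
is quasi-invariant. It is ergodic, or hyperfinite, exactly when $\nu$ is. By a
theorem of Ditzen \cite{Di} (see also \cite{CM2}), the ergodic quasi-invariant
measures form a Borel subset of $P(Y)$. Hence so do the ergodic measures. Note
also that if $\nu$ is ergodic and $m$ is invariant, then $\nu \ll m$ or $\nu
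\perp m$, since the saturation of an $m$-null set is $m$-null.

For finite $L \subseteq G$ put
\[ R_L(\nu) = \inf_q \sum_{\gamma \in L} \int \| q(\gamma y) - \gamma q(y) \|
   \ud\nu(y), \]
where $q$ ranges over the Borel maps $Y \to P(G)$. We use the
Connes--Feldman--Weiss theorem \cite{CFW} in this form: {\it if $\nu$ is
quasi-invariant and $R_L(\nu) = 0$ for all $L$, then $\nu$ is hyperfinite.}

A {\it mixture} of a Borel set $M \subseteq P(Y)$ is a measure $\int \nu
\ud\rho(\nu)$ with $\rho \in P(M)$. The following separation theorem is due to
Mokobodzki. We include a proof for the convenience of the reader.

\begin{lemma}\label{l:separation}
Let $m \in P(Y)$ and let $M \subseteq P(Y)$ be Borel. If every mixture of $M$ is
singular to $m$, then there is a Borel set $N$ with $m(N) = 0$ and $\nu(N) = 1$
for all $\nu \in M$.
\end{lemma}

\begin{proof}
Give $Y$ a compact metrizable topology with the same Borel sets. Put
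$\capa(\emptyset) = 0$, and for nonempty $A \subseteq P(Y)$ put
\[ \capa(A) = \inf_f\, \sup_{\nu \in A}
   \Big( \int f \ud m + \int (1-f) \ud\nu \Big), \]
where $f \colon Y \to [0,1]$ is Borel. This set function is monotone. We check
that it is a capacity.

Suppose that $A_n$ increases to $A$, and let $r = \lim \capa(A_n)$. Choose $f_n$
with
\[ \int f_n \ud m + \int (1-f_n) \ud\nu \leq r + 1/n \qquad (\nu \in A_n). \]
By weak compactness in $L^2(m)$ and Mazur's theorem, there are convex
combinations $f'_n$ of $\{f_k : k \geq n\}$ that converge $m$-almost
everywhere. They satisfy the same inequalities. By Fatou's lemma, $f = \limsup
f'_n$ witnesses $\capa(A) \leq r$.

Next suppose that $A$ is compact. Its closed convex hull $\hat A$ is the set of
its mixtures, so the supremum over $A$ equals the supremum over $\hat A$. For a
fixed $\nu$, the infimum over $f$ is $\|m \wedge \nu\|$, whether $f$ ranges over
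Borel or over continuous functions. The minimax theorem, applied to continuous
$f$ and to $\hat A$, now shows that
\[ \capa(A) = \sup_{\nu \in \hat A} \|m \wedge \nu\| \]
and that continuous functions suffice to compute $\capa(A)$. In particular, if
$\capa(A) < r$, then $\capa(U) < r$ for some open $U \supseteq A$.

By hypothesis $\capa$ vanishes on the compact subsets of $M$. Choquet's
capacitability theorem \cite[30.13]{Ke} gives $\capa(M) = 0$. Choose $f_n$
witnessing $\capa(M) < 2^{-n}$, and let $N = \{y : f_n(y) \to 1\}$.
\end{proof}

We deduce that, off a null set, every ergodic measure can be approximated by
absolutely continuous ones.

\begin{lemma}\label{l:approx}
Let $G \actson (Y,m)$ be measure preserving and let $\mcF$ be a countable set of
bounded Borel functions on $Y$. There is an invariant conull Borel set $Y'$ such
that for every ergodic $\nu \in P(Y')$ one can find probability measures $\nu_n
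\ll m$ with the following properties:
\begin{enumerate}
\item\label{ap:weak} $\int f \ud\nu_n \to \int f \ud\nu$ for all $f \in \mcF$;
\item\label{ap:RN} $\limsup_n \| f \cdot \gamma_*\nu_n - f' \cdot \nu_n \| \leq
\| f \cdot \gamma_*\nu - f' \cdot \nu \|$ for all $f, f' \in \mcF$, $\gamma \in
G$;
\item\label{ap:Reiter} $\liminf_n R_L(\nu_n) \geq R_L(\nu)$ for all finite $L
\subseteq G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a countable algebra generating the Borel sets of $Y$. To compute $R_L(\nu)$,
it is enough to use those $q$ that are simple over this algebra and have
finitely supported rational values. So $R_L(\nu)$ is the infimum of the
integrals of a fixed countable set of bounded Borel functions. Likewise, the
norm in \eqref{ap:RN} is a supremum of countably many such integrals. For
rational $r$, the sets
\[ \{\nu : R_L(\nu) > r\}, \qquad
   \{\nu : \| f \cdot \gamma_*\nu - f' \cdot \nu \| < r\} \]
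are therefore Borel and contain their own mixtures. The same is true of
$\{\nu : |\int f \ud\nu - u| < r\}$ for $u \in \Q(i)$. Let $\mcK$ be the
countable family of finite intersections of all these sets.

Suppose that $K \in \mcK$ has no member that is absolutely continuous with
respect to $m$. Let $M$ be the Borel set of its ergodic members, and consider a
mixture $\bar\nu = \int \nu \ud\rho(\nu)$ of $M$. The singular part of $\bar\nu$
is carried by an invariant $m$-null Borel set $N$. Each $\nu \in M$ gives $N$
measure $0$ or $1$. If $M_0 = \{\nu \in M : \nu(N) = 0\}$ had positive
$\rho$-measure, then $\rho(M_0)^{-1}\int_{M_0} \nu \ud\rho$ would be an
absolutely continuous member of $K$. Hence $\bar\nu \perp m$. By Lemma
\ref{l:separation}, some $m$-null Borel set $N_K$ carries every ergodic member
of $K$.

Let $Y'$ be the complement of the saturation of the union of these sets $N_K$.
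If $\nu \in P(Y')$ is ergodic, then every $K \in \mcK$ containing $\nu$ has an
absolutely continuous member. Enumerate these $K$, and choose $\nu_n \ll m$ in
the intersection of the first $n$ of them.
\end{proof}

Now let $Y = W \times Z^I$. For a finite measure $\nu$ on $Y$ and $A \subseteq
I$, let $\nu^A$ be the product of $\zeta^A$ with the marginal of $\nu$ on $W
\times Z^{I \setminus A}$. In other words, the coordinates in $A$ are sampled
afresh. Call $\nu$ {\it $A$-continuous} if $\nu \ll \nu^A$. We need two
observations.
\begin{enumerate}
\item[(C1)] If $\nu \ll \omega^A$ for some finite measure $\omega$, then $\nu$ is
$A$-continuous. Indeed, a density vanishes almost everywhere on the set where
its average over $Z^A$ vanishes. Consequently $A$-continuity passes to
absolutely continuous measures and to subsets of $A$.
\item[(C2)] If $\nu$ is $A$-continuous and $A'$-continuous, then it is $(A \cup
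A')$-continuous, because $\nu \ll \nu^A \ll (\nu^{A'})^A = \nu^{A \cup A'}$.
\end{enumerate}
We also note that for probability densities $k, k'$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{e:affinity}
\Big( \int \sqrt{k k'} \Big)^2 \leq \int \min(k,k') \int \max(k,k')
\leq 2 - \|k - k'\|_1 .
\end{equation}

\begin{lemma}\label{l:shift}
Let $\Gamma \actson (Y,m) = (W \times Z^I, \mu_W \times \zeta^I)$ be a regular
shift. There is an invariant conull Borel set $Y'$ such that every ergodic,
quasi-invariant, non-hyperfinite $\nu \in P(Y')$ satisfies one of the following:
\begin{enumerate}
\item\label{sh:cont} $\nu$ is not singular to $\nu^I$;
\item\label{sh:exc} there is a Borel assignment of a nonempty finite set $F(y)
\subseteq I$ to $\nu$-almost every $y = (x,z)$ such that $F(\gamma y) =
\alpha(\gamma,x)F(y)$, and such that for each $i$ the restriction of $\nu$ to
$\{y : i \in F(y)\}$ is singular to $\nu^{\{i\}}$.
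\end{enumerate}
\end{lemma}

\begin{proof}
For $N \geq 2$, let $\beta_N \in P(2^I)$ be the law of a random set that contains
each $i$ independently with probability $1/N$. For $\omega \in P(Y)$, let
$\omega^{(N)} \in P(Y \times 2^I)$ be the law of $(y,A)$, where $A$ has law
$\beta_N$ and $y$ has conditional law $\omega^A$. For each Borel $B \subseteq Y
\times 2^I$ there is a bounded Borel function $f_{B,N}$ such that
\[ (\omega \times \beta_N)(B) - \omega^{(N)}(B) = \int f_{B,N} \ud\omega
   \qquad (\omega \in P(Y)). \]
Let $\mcF$ contain the functions $f_{B,N}$, for all $N$ and all $B$ in a
countable generating algebra. Let it also contain the rational simple functions
over a countable generating algebra of subsets of $Y$, each of which depends
only on $x$ and finitely many $z_i$. Take $Y'$ from Lemma \ref{l:approx}. Let
$\nu$ be as in the statement, with approximations $\nu_n$.

\begin{claim}\label{c:noise}
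For some $N$, the measures $\nu \times \beta_N$ and $\nu^{(N)}$ are not mutually
singular.
\end{claim}

\begin{proof}
Suppose otherwise. By the choice of the functions $f_{B,N}$,
\begin{equation}\label{e:far}
\| \nu_n \times \beta_N - \nu_n^{(N)} \| \to 2 \quad \text{for every } N.
\end{equation}
Since $\nu$ is not hyperfinite, $R_L(\nu) > \eta > 0$ for some finite $L$ and
some $\eta$. Fix $\varepsilon > 0$ with $10|L|\varepsilon < \eta$.

For $\gamma \in L$, approximate the density of $\nu$ with respect to
$\gamma^{-1}_*\nu$ by a simple function $r_\gamma \geq 0$ from $\mcF$, so that
$\|\nu - r_\gamma \cdot \gamma^{-1}_*\nu\| < \varepsilon^2$. These functions
depend only on $x$ and on the coordinates in some finite set $I_0$. Fix $N \geq
2$ with $|I_0|/N < \varepsilon$. Take $n$ large and write $\nu_n = \varphi^2 m$
with $\varphi \geq 0$ Borel. Then $R_L(\nu_n) > \eta$. Moreover, Lemma
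\ref{l:approx}\eqref{ap:RN} and the inequality $|u - u'|^2 \leq |u^2 - u'^2|$ for
$u, u' \geq 0$ give
\begin{equation}\label{e:almost}
\| \varphi - \sqrt{r_\gamma}\, (\varphi \circ \gamma) \|_{L^2(m)} < \varepsilon
\qquad (\gamma \in L).
\end{equation}

For a function $\psi$ on $Y$ and $y = (x,z)$, let $\psi_{y,A}$ be the function on
$Z^A$ obtained by freezing $x$ and the coordinates of $z$ outside $A$. We view
$L^2(Z^A)$ as a subspace of $L^2(Z^I)$. Put
\[ \xi(y,A) = \varphi_{y,A} / \|\varphi_{y,A}\|, \]
with $\xi(y,A) = 1$ if the norm is zero or infinite. The density of $\nu_n^A$
with respect to $m$ is $\|\varphi_{y,A}\|^2$. A function that does not depend on
the coordinates in $A$ has the same integral under $\nu_n$ and $\nu_n^A$. So, by
\eqref{e:affinity} and \eqref{e:far}, if $n$ was taken large enough then
\begin{equation}\label{e:small}
\iint \langle \xi(y,A), 1 \rangle \ud\nu_n \ud\beta_N
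= \iint \varphi(y)\, \|\varphi_{y,A}\| \ud m \ud\beta_N < \varepsilon .
\end{equation}

Fix $\gamma \in L$ and let
\[ D(y,A) = \| \xi(\gamma y, \alpha(\gamma,x)A) - \gamma_x\, \xi(y,A) \| . \]
This does not depend on the coordinates in $A$, and it is at most $2$. Note that
\[ (\varphi \circ \gamma)_{y,A} = \gamma_x^{-1} \varphi_{\gamma y,
\alpha(\gamma,x)A}. \]
Suppose that $A \cap I_0 = \emptyset$, so that $(r_\gamma)_{y,A}$ is a constant.
For unit vectors $\xi, \xi'$ and scalars $u, u' \geq 0$ one has $u\|\xi - \xi'\|
\leq 2\|u\xi - u'\xi'\|$. Therefore, for $m$-almost every $y$,
\[ \|\varphi_{y,A}\|\, D(y,A) \leq
   2\, \big\| \big(\varphi - \sqrt{r_\gamma}\,(\varphi \circ \gamma)\big)_{y,A}
   \big\| . \]
Squaring, integrating against $m$ and using \eqref{e:almost}, we get $\int
D(y,A)^2 \ud\nu_n \leq 4\varepsilon^2$. The sets $A$ that meet $I_0$ have
$\beta_N$-measure less than $\varepsilon$. Hence
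\begin{equation}\label{e:D}
\iint D \ud\nu_n \ud\beta_N \leq 4\varepsilon .
\end{equation}

Finally define $q \colon Y \to P(\Gamma)$ by $q(y) = \int Q_x(\xi(y,A))
\ud\beta_N(A)$. The measure $\beta_N$ is invariant under $\alpha(\gamma,x)$, and
$0 \leq \langle \xi(y,A),1 \rangle \leq 1$. So Lemma \ref{l:Q}, \eqref{e:small}
and \eqref{e:D} give
\[ \int \| q(\gamma y) - \gamma q(y) \| \ud\nu_n \leq 10\varepsilon
   \qquad (\gamma \in L). \]
Thus $R_L(\nu_n) \leq 10|L|\varepsilon < \eta$, a contradiction.
\end{proof}

\begin{claim}\label{c:cofinite}
There are a finite set $F_0 \subseteq I$ and a Borel set $B$ with $\nu(B) > 0$
such that $\nu|B$ is $(I \setminus F_0)$-continuous.
\end{claim}

\begin{proof}
Take $N$ from Claim \ref{c:noise}. There is a Borel set $S \subseteq Y \times
2^I$ of positive $\nu \times \beta_N$-measure on which $\nu \times \beta_N \ll
\nu^{(N)}$. Let $S_A = \{y : (y,A) \in S\}$. For $\beta_N$-almost every $A$ we
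have $\nu|S_A \ll \nu^A$, so $\nu|S_A$ is $A$-continuous by (C1).

By martingale convergence on $2^I$, there are a finite set $F_0$, a subset $A_0
\subseteq F_0$ and a set of $y$ of positive $\nu$-measure for which
\[ \beta_N \big( \{A : y \in S_A\} \bigm| A \cap F_0 = A_0 \big) > 1 - 1/N . \]
Partition $I \setminus F_0$ into sets $A_1, \dots, A_N$ by assigning the indices
independently and uniformly at random. Each $A_0 \cup A_l$ has the law $\beta_N$
conditioned on $A \cap F_0 = A_0$. So each $y$ as above belongs to
\[ B = \bigcap_{l=1}^N S_{A_0 \cup A_l} \]
with positive probability. By Fubini's theorem there is a partition for which
$\nu(B) > 0$ and $\nu|B$ is $(A_0 \cup A_l)$-continuous for every $l$. Now apply
(C1) and (C2).
\end{proof}

For $i \in I$, the Lebesgue decomposition gives a Borel set $Y_i$ such that $\nu
\ll \nu^{\{i\}}$ on $Y_i$ and $\nu \perp \nu^{\{i\}}$ off $Y_i$. Up to $\nu$-null
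sets, $Y_i$ is the largest set on which $\nu$ is $\{i\}$-continuous. Put $F(y) =
\{i : y \notin Y_i\}$.

If a measure $\omega$ is concentrated on $\{(x,z) : \alpha(\gamma,x)i = j\}$,
then $\gamma_*(\omega^{\{i\}}) = (\gamma_*\omega)^{\{j\}}$. Since $\nu$ is
quasi-invariant, it follows that $\gamma$ maps the part of $Y_i$ where
$\alpha(\gamma,x)i = j$ into $Y_j$, up to a null set. Applying this to
$\gamma^{-1}$ as well, we obtain $F(\gamma y) = \alpha(\gamma,x)F(y)$ almost
everywhere.

By Claim \ref{c:cofinite}, $F(y) \subseteq F_0$ for almost every $y \in B$. So by
ergodicity $|F(y)|$ is almost everywhere equal to a finite constant. If the
constant is positive, then \eqref{sh:exc} holds. If it is zero, then $\nu|B$ is
$\{i\}$-continuous for each $i \in F_0$, and hence $I$-continuous by (C2). In
that case \eqref{sh:cont} holds.
\end{proof}

\begin{cor}\label{c:bernoulli}
The Bernoulli shift $\Gamma \actson (X,\mu)$ has an invariant conull Borel set
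$X'$ such that every ergodic, non-hyperfinite $\nu \in P(X')$ satisfies $\nu \ll
\mu$.
\end{cor}

\begin{proof}
Apply Lemma \ref{l:shift} with $W$ a point and $I = \Gamma$. We may assume that
$\nu$ is quasi-invariant. In case \eqref{sh:exc}, the uniform measure on $F(y)$
defines an equivariant map to $P(\Gamma)$, which would make $\nu$ hyperfinite.
So $\nu$ is not singular to $\nu^I = \mu$. Since $\nu$ is ergodic, $\nu \ll \mu$.
\end{proof}

For the co-induced actions, case \eqref{sh:exc} selects finitely many
$\Delta$-orbits in each $\Gamma$-orbit. This alone does not contradict
non-hyperfiniteness, and we need to use the torus. The proof of the next lemma
records the directions in which Fourier mass escapes to infinity, in the manner
of the defect measures of G\'erard \cite{Ge} and Tartar \cite{Ta}.

\begin{lemma}\label{l:torus}
Let $\Delta \leq \SL_2(\Z)$ act on $(Y,m) = (W \times \T^2, \mu_W \times h)$ by
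\[ \delta \cdot (w,z) = (\delta w,\ \delta z + \tau(\delta,w)), \]
where $\tau$ is Borel and $\mu_W$ is invariant. There is an invariant conull
Borel set $Y'$ with the following property. If $\nu \in P(Y')$ is ergodic,
quasi-invariant and singular to $\nu_W \times h$, where $\nu_W$ is its marginal
on $W$, then $\nu$ is hyperfinite.
\end{lemma}

\begin{proof}
Choose a countable, $\Delta$-invariant, unital $*$-algebra $\mcF_0$ over $\Q(i)$
that separates the points of $Y$ and consists of finite sums $\sum_v f_v(w)
e_v(z)$, with each $f_v$ bounded and Borel. Let $\mcF$ consist of $\mcF_0$ and of
the functions $1_B(w,z) - \int 1_B(w,z') \ud h(z')$, for $B$ in a countable
generating algebra. Take $Y'$ from Lemma \ref{l:approx}. Let $\nu$ be as in the
statement, with approximations $\nu_n = \varphi_n^2 m$, where $\varphi_n \geq 0$.

By the choice of $\mcF$ we have $\|\nu_n - (\nu_n)_W \times h\| \to 2$. The
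Fourier coefficients in the variable $z$ satisfy
\[ |\hat\varphi_n(w,v)|^2 \leq \|\varphi_n(w,\cdot)\|_2 \int \varphi_n(w,z)
   \ud h(z). \]
So \eqref{e:affinity} gives
\begin{equation}\label{e:escape}
\int |\hat\varphi_n(w,v)|^2 \ud\mu_W(w) \to 0 \quad \text{for each } v \in \Z^2.
\end{equation}
The same then holds with $f\varphi_n$ in place of $\varphi_n$, for each $f \in
\mcF_0$.

Let $\mcH$ be the ultrapower of $L^2(m)$ along a non-principal ultrafilter on
$\N$. Bounded operators on $L^2(m)$ act on $\mcH$ coordinatewise. The algebra
$\mcF_0$ is dense in $L^2(\nu)$. By Lemma \ref{l:approx}\eqref{ap:weak}, the
formula $Jf = (f\varphi_n)_n$ extends to an isometry $J \colon L^2(\nu) \to
\mcH$, which commutes with multiplication by elements of $\mcF_0$.

We check that $J$ also intertwines the Koopman representations. Let $k =
(\mathrm{d}\delta_*\nu/\mathrm{d}\nu)^{1/2}$, and put $U_\delta\psi = \psi \circ
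\delta^{-1}$ on $L^2(m)$ and $U^\nu_\delta f = k \cdot (f \circ \delta^{-1})$ on
$L^2(\nu)$. For $r \in \mcF_0$ with $r \geq 0$, Lemma
\ref{l:approx}\eqref{ap:RN} gives
\[ \| U_\delta J1 - Jr \|^2 \leq \limsup_n \| \delta_*\nu_n - r^2 \nu_n \|
   \leq \| k^2 - r^2 \|_{L^1(\nu)} . \]
Such $r$ approximate $k$ in $L^2(\nu)$, because the uniform closure of $\mcF_0$
is closed under absolute values. Hence $U_\delta J1 = Jk$. Multiplying by $f
\circ \delta^{-1}$ for $f \in \mcF_0$, we get $U_\delta J = J U^\nu_\delta$.

Let $\PP^1$ be the real projective line. For $\sigma \in C(\PP^1)$, let
$M_\sigma$ be the operator on $L^2(m)$ that multiplies $\hat\psi(w,v)$ by
$\sigma(\R v)$ if $v \neq 0$, and by $0$ if $v = 0$. It commutes with functions
of $w$. For fixed $u \in \Z^2$, the difference $\sigma(\R(v+u)) - \sigma(\R v)$
tends to $0$ as $v \to \infty$. So \eqref{e:escape} implies
\[ M_1 J = J, \qquad (M_\sigma f - f M_\sigma) J = 0 \quad (f \in \mcF_0). \]
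Therefore $\Phi(\sigma) = J^* M_\sigma J$ commutes with $\mcF_0$. This algebra
generates $L^\infty(\nu)$, which is maximal abelian, so $\Phi(\sigma) \in
L^\infty(\nu)$. The map $\Phi$ is linear, positive and unital. Hence there is a
Borel map $y \mapsto \omega_y \in P(\PP^1)$ with $\Phi(\sigma)(y) = \int \sigma
\ud\omega_y$ almost everywhere.

The operator $U_\delta$ sends functions of frequency $v$ to functions of
frequency $\delta^* v$. Thus $U_\delta M_\sigma U_\delta^{-1} = M_{\sigma \circ
(\delta^*)^{-1}}$. Since $J$ intertwines the Koopman representations, it follows
that $\omega_{\delta y} = (\delta^*)_*\omega_y$ for $\nu$-almost every $y$.

A discrete subgroup of $\SL_2(\R)$ acts topologically amenably on $\PP^1$
\cite[Theorem 5.4.1]{BO}. So there are continuous maps $\theta_j \colon \PP^1
\to P(\Delta)$ with
\[ \sup_{\ell \in \PP^1} \| \theta_j(\delta^*\ell) - \delta\,\theta_j(\ell) \|
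   \to 0 \qquad (\delta \in \Delta). \]
The maps $q_j(y) = \int \theta_j \ud\omega_y$ show that $R_L(\nu) = 0$ for every
finite $L \subseteq \Delta$. Hence $\nu$ is hyperfinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:singular}]
We return to the notation of Section \ref{s:action}. By Lemma \ref{l:action},
Lemma \ref{l:shift} applies to the action of $\Gamma$ on $\T^2 \times Y$, and
Lemma \ref{l:torus} applies to the action of $\Delta$. Let $\Omega'$ be a
$\Gamma$-invariant conull Borel set that is contained in the two sets given by
these lemmas and projects into the set $X'$ of Corollary \ref{c:bernoulli}.

Let $\nu \in P(\Omega')$ be ergodic and not hyperfinite. We may assume that it
is quasi-invariant. By ergodicity it is concentrated on one fiber $\{s\} \times
Y$.

Suppose that case \eqref{sh:exc} of Lemma \ref{l:shift} holds, with $|F(y)| = n$
almost everywhere. The indices in $F(y)$ name $n$ of the $\Delta$-orbits in
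$\Gamma y$, and by equivariance these orbits depend only on $\Gamma y$. So, after
removing an invariant $\nu$-null set, the set $B = \{y : 0 \in F(y)\}$ is
$\Delta$-invariant and meets each $\Gamma$-orbit in exactly $n$ orbits of
$\Delta$. In particular $\nu(B) > 0$.

Every non-null $\Delta$-invariant subset of $B$ meets almost every
$\Gamma$-orbit. Hence $B$ splits into at most $n$ non-null $\Delta$-invariant
sets $B_l$ on which $\Delta$ is ergodic. Each $\nu|B_l$ is quasi-invariant under
$\Delta$. It is singular to $\nu^{\{0\}}$, and therefore to $(\nu|B_l)^{\{0\}}$.
By Lemma \ref{l:torus}, $E_\Delta$ is hyperfinite $\nu$-almost everywhere on each
$B_l$, and so on $B$. But $E_\Delta|B$ has index $n$ in $E_\Gamma|B$, and $B$
meets almost every $\Gamma$-orbit. Thus $\nu$ is hyperfinite, a contradiction.

So case \eqref{sh:cont} holds. That is, as a measure on $Y$, $\nu$ is not singular
to $\nu_X \times h^I$, where $\nu_X$ is its marginal on $X_0$. The measure
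$\nu_X$ is ergodic and concentrated on $X'$. It is not hyperfinite, since the
projection is an equivariant map between free actions. Corollary
\ref{c:bernoulli} gives $\nu_X \ll \mu$. Hence $\nu$ is not singular to $m_s$,
and by ergodicity $\nu \ll m_s$.
\end{proof}

\section{Proof of the main theorem}\label{s:proofthm}

It remains to rule out the homomorphisms that do respect the measure class.

Let $\hat Y = Y \times \N$, and let $\hat m$ be the product of $m$ with counting
measure. For $t \in \T^2$, let $\hat E_t$ be the relation on $\hat Y$ in which
$(y,n)$ and $(y',n')$ are equivalent when $y E_t y'$. It preserves $\hat m$.
Write $s \preceq t$ if there are measurable maps $g \colon Y \to \hat Y$ and $g'
\colon \hat Y \to Y$ such that $g_*m \ll \hat m$ and, for $m$-almost every $y$,
\[ g'(g(y)) = y, \qquad g(\gamma \cdot_s y)\ \hat E_t\ g(y) \quad
   (\gamma \in \Gamma). \]
Modulo null sets, $g$ and $g'$ range over Polish spaces of measurable maps, whose
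elements have jointly Borel representatives. The conditions above are Borel in
$(s,t,g,g')$. So $\preceq$ is an analytic subset of $\T^2 \times \T^2$.

Let $\Lambda = \langle a,b \rangle$ act on $\Z^2$ by $v \mapsto \lambda^* v$, and
let $v_1, v_2$ be the standard basis of $\Z^2$. Burger \cite{Bu} showed that for
every non-amenable subgroup of $\SL_2(\Z)$, the semidirect product with $\Z^2$
has property (T) relative to $\Z^2$. So there is $\varepsilon_0 > 0$ such that
\begin{equation}\label{e:T}
\max_{u \in \{a,b,v_1,v_2\}} \| \pi(u)\xi - \xi \| \geq \varepsilon_0 \|\xi\|
\end{equation}
for every unitary representation $\pi$ of $\Lambda \ltimes \Z^2$ and every $\xi$
orthogonal to the $\Z^2$-invariant vectors.

\begin{lemma}\label{l:countable}
For each $t$, the set $\{s : s \preceq t\}$ is countable.
\end{lemma}

\begin{proof}
Equip $\hat E_t$ with the $\sigma$-finite measure
\[ \tilde m(S) = \int |\{y' : (y,y') \in S\}| \ud\hat m(y). \]
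Suppose that $g$ witnesses $s \preceq t$. Restrict $g$ to an $E_s$-invariant
conull Borel set on which it is an injective Borel homomorphism, and use it to
transport the actions of $\Gamma$ and $\Delta$ to its image. The transported
orbits lie in classes of $\hat E_t$. So these actions preserve $\hat m$, as well
as $g_*m$. By ergodicity, the density of $g_*m$ is constant $g_*m$-almost
everywhere. Thus $g_*m$ is the normalized restriction of $\hat m$ to a Borel set
$D_s$ of finite positive measure, which we may take to be invariant under the
transported actions.

Write $\delta_s$ for the transformation of $D_s$ given by $\delta \in \Delta$,
and let $p_s = p \circ g^{-1} \colon D_s \to \T^2$. Then
\begin{equation}\label{e:ps}
p_s(\lambda_s y) = \lambda\, p_s(y) \quad (\lambda \in \Lambda), \qquad
p_s(c_s y) = c\, p_s(y) + s .
\end{equation}
Consider the point
\[ \Theta(s) = \big( 1_{D_s},\ 1_{D_s}\, e_{v_1} \circ p_s,\ 1_{D_s}\, e_{v_2}
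   \circ p_s,\ 1_{\mathrm{graph}(a_s)},\ 1_{\mathrm{graph}(b_s)} \big) \]
of the separable space $L^2(\hat m)^3 \times L^2(\tilde m)^2$. If the lemma
fails, there is some $r \preceq t$ such that every neighborhood of $\Theta(r)$
contains $\Theta(s)$ for uncountably many $s$.

For each $s \preceq t$, define operators on $L^2(\hat E_t \cap (D_s \times D_r),
\tilde m)$ by
\begin{align*}
(\pi_s(\lambda)\xi)(y,y') &= \xi(\lambda_s^{-1} y,\ \lambda_r^{-1} y'), \\
(\pi_s(v)\xi)(y,y') &= e_v\big(p_s(y) - p_r(y')\big)\, \xi(y,y').
\end{align*}
By \eqref{e:ps} they form a unitary representation of $\Lambda \ltimes \Z^2$. Its
$\Z^2$-invariant vectors are those supported where $p_s(y) = p_r(y')$. Let
$\xi_s$ be the indicator function of the diagonal. Then
\begin{align*}
\|\xi_s\|^2 &= \hat m(D_s \cap D_r), \\
\langle \pi_s(\lambda)\xi_s, \xi_s \rangle &=
  \tilde m\big(\mathrm{graph}(\lambda_s) \cap \mathrm{graph}(\lambda_r)\big), \\
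\langle \pi_s(v)\xi_s, \xi_s \rangle &=
  \int_{D_s \cap D_r} (e_v \circ p_s)\, \overline{(e_v \circ p_r)} \ud\hat m .
\end{align*}
For $\lambda \in \{a,b\}$ and $v \in \{v_1,v_2\}$, all these quantities tend to
$\hat m(D_r)$ as $\Theta(s) \to \Theta(r)$. So $\|\pi_s(u)\xi_s - \xi_s\| \to 0$
for the four generators $u$. The projection onto the $\Z^2$-invariant vectors
commutes with $\pi_s$, because $\Z^2$ is normal. Applying \eqref{e:T} to the
component of $\xi_s$ orthogonal to these vectors, we find that
\[ \hat m\big(\{ y \in D_s \cap D_r : p_s(y) \neq p_r(y) \}\big) \to 0 . \]

Hence, for uncountably many $s$, the set $B_s = \{y \in D_s \cap D_r : p_s(y) =
p_r(y)\}$ has measure greater than $\hat m(D_s)/2$. For these $s$ the set $B_s
\cap c_s^{-1}B_s$ is not null, and on it \eqref{e:ps} gives $p_r(c_s y) - c\,
p_r(y) = s$. So uncountably many of the disjoint sets
\[ \big\{ (y,y') \in \hat E_t \cap (D_r \times D_r) : p_r(y') - c\, p_r(y) = s
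   \big\} \]
have positive measure. This is impossible, since $\tilde m$ is $\sigma$-finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega'$ be given by Theorem \ref{t:singular}, and let $\Omega_t = \Omega'
\cap (\{t\} \times Y)$. The Borel set $\{t : m_t(\Omega_t) = 1\}$ is conull in
$\T^2$, so it contains a Cantor set $C_0$. The restriction of $\preceq$ to $C_0
\times C_0$ is analytic, and so has the Baire property. By Lemma
\ref{l:countable} and the Kuratowski--Ulam theorem it is meager. Mycielski's
theorem \cite[19.1]{Ke} gives a Cantor set $C \subseteq C_0$ such that $s
\not\preceq t$ for all distinct $s,t \in C$. Let $\Omega = \bigcup_{t \in C}
\Omega_t$.

The action of $\Gamma$ on $\Omega$ is free, and each $m_t$ is mixing by Lemma
\ref{l:action}. An ergodic invariant probability measure on $\Omega_t$ is not
hyperfinite. By Theorem \ref{t:singular} it is absolutely continuous with respect
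to $m_t$, and hence equal to $m_t$. By the ergodic decomposition, this proves
(1).

For (2), let $s,t \in C$, and identify $\Omega_s$ and $\Omega_t$ with conull
subsets of $Y$. Suppose that $m(B) > 0$ and that $f$ is a countable-to-one Borel
homomorphism from $E_s|B$ to $E_t|\Omega_t$. Composing with a Borel map that
moves each point of the saturation of $B$ into $B$ within its orbit, we may
assume that $B$ is invariant and conull.

The measure $f_*m$ is ergodic, since preimages of invariant sets are invariant.
It is not hyperfinite, since otherwise $E_s$ would be hyperfinite on an
$m$-conull set. Theorem \ref{t:singular} therefore gives $f_*m \ll m$. By the
Lusin--Novikov theorem there is a Borel map $n \colon B \to \N$ such that $g(y) =
(f(y), n(y))$ is injective. Then $g$ has a Borel left inverse, it is a
homomorphism into $\hat E_t$, and $g_*m \ll \hat m$. So $s \preceq t$, and hence
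$s = t$.
\end{proof}

Corollary \ref{cor:antichain} follows at once. For Corollary \ref{cor:AK},
identify $C$ with $2^{\N}$ and let $E_A$ be the restriction of $E_\Gamma$ to
$\bigcup_{t \in A} \Omega_t$. If $A \subseteq A'$, the inclusion is a reduction.
Conversely, suppose that $f$ reduces $E_A$ to $E_{A'}$, and let $s \in A$. Since
$m_s$ is ergodic, $f$ maps an $m_s$-conull set into a single fiber $\Omega_t$
with $t \in A'$. Theorem \ref{main} gives $s = t$. Thus $A \subseteq A'$.

\end{document}
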